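\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Homotopy types of symplectic hypersurfaces]{Infinitely many homotopy types of homologous symplectic hypersurfaces in every closed symplectic manifold of dimension at least $6$}
\author{Claude}
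\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed symplectic manifold of dimension at least $6$ contains infinitely many connected symplectic submanifolds of codimension $2$ which lie in one homology class and have distinct homotopy types. For an integral symplectic form $\omega$, the class can be the dual of $k[\omega]$ for any large $k$. In dimension $6$, none of the submanifolds is homotopy equivalent to a complex surface. The proof combines a twisting construction in a Darboux ball with an extension theorem for symplectic hypersurfaces with contact boundary. In the appendix, we find such an infinite family of degree $8$ in $\CP^3$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the number of homotopy types of connected \emph{symplectic hypersurfaces}, that is, symplectic submanifolds of codimension $2$, within a single homology class. Algebraic geometry suggests that this number should be small. Smooth complex hypersurfaces of a given degree in $\CP^n$ are all isotopic, and by the Lefschetz theorem their homology agrees with that of $\CP^n$ in degrees $\le n-2$. On a closed integral symplectic manifold $(X,\omega)$, Donaldson \cite{Do} constructed hypersurfaces dual to $k[\omega]$, for large $k$, which have the same Lefschetz property. Auroux \cite{Au97} proved that they are unique up to isotopy.

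In dimension $4$, a homology class can contain infinitely many isotopy classes of connected symplectic surfaces \cite{FS,Sm}, but the adjunction formula allows only one genus. Oba \cite{Oba} showed that the situation changes in dimension $6$. Using hyperelliptic Lefschetz fibrations, he constructed a blow-up of $S^2\times\CP^2$ containing infinitely many homologous, homotopy inequivalent symplectic hypersurfaces without complex structures. Products with $2$-spheres then give examples in higher dimensions. We prove that no special ambient manifold is needed.

\begin{theorem}\label{thm:main}
Every closed symplectic manifold $(X,\omega)$ of dimension $2n\ge 6$ contains infinitely many connected symplectic hypersurfaces which are homologous to one another and pairwise homotopy inequivalent. If $n=3$, they can be chosen so that none is homotopy equivalent to a compact complex surface.
\end{theorem}

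By the adjunction formula, the bound on the dimension is sharp. When $[\omega]$ is integral, we can prescribe both the homology class and the group that distinguishes the hypersurfaces. Homology has integer coefficients unless stated otherwise.

\begin{theorem}\label{thm:integral}
Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge6$, let $a\in H^2(X;\Z)$ be a lift of $[\omega]$, and let $r\ge1$. There is an integer $k_0$ with the following property. For every $k\ge k_0$ and every finite abelian group $G$ that can be generated by $r$ elements, there is a connected symplectic hypersurface $Y\subset X$ Poincar\'e dual to $ka$ with
\[
H_{n-2}(Y)\cong H_{n-2}(X)\oplus\Z^r\oplus G .
\]
\end{theorem}

The point is that $k_0$ does not depend on $G$. In particular, for $n\ge3$, every sufficiently large degree in $(\CP^n,\FS)$ contains infinitely many homotopy types of symplectic hypersurfaces. For $\CP^3$ a separate construction gives an explicit degree.

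\begin{theorem}\label{thm:octic}
There are a finitely generated abelian group $G_0$ and connected symplectic hypersurfaces $Y_m$ $(m\ge1)$ of degree $8$ in $(\CP^3,\FS)$ with $H_1(Y_m)\cong G_0\oplus\Z/m$.
\end{theorem}

In $\CP^3$ the diffeomorphism type is unique in each degree $\le3$ (see \cite{Hind} and \cite[Appendix A]{Oba}), and a symplectic quartic is a homology K3 surface \cite[Question 4.7 and the discussion after it]{Li}. We do not determine the least degree with infinitely many homotopy types; Theorem \ref{thm:octic} places it between $4$ and $8$. Li \cite[Remark 4.8]{Li} also reports that McLean has constructed symplectic hypersurfaces of large degree with $b_1>0$. We have not seen that construction, and we do not claim the failure of the Lefschetz property by itself as new.

The proof of Theorem \ref{thm:integral} has two parts. First, we construct a Liouville domain $Q\subset\C^n$ and symplectic hypersurfaces $U_m\subset Q$ which coincide near $\del Q$ and have $H^n(U_m)\cong\Z\oplus\Z/m$. They have complex dimension $n-1$, so they cannot be Weinstein. We build them from the Liouville domains with disconnected boundary of Geiges \cite{Ge} and Mitsumatsu \cite{Mi} (the first such domains are due to McDuff \cite{Mc}). The parameter $m$ comes from a twisting operation which, in dimension $6$, is that of Oba \cite[Section 4.1]{Oba} and goes back to the braiding constructions of \cite{FS,ADK}.

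Second, we place $Q$ in a Darboux ball and close up all the $U_m$ with one and the same piece, which satisfies the Lefschetz theorem in $X\setminus Q$. This extension theorem is a higher-dimensional relative of the symplectic hats of Etnyre and Golla \cite{EG}. Its proof adds a fixed section concentrated on $Q$ to a section of Donaldson type, an idea used for isotropic submanifolds by Auroux, Gayet and Mohsen \cite{AGM}. It also uses transversality along a contact distribution, as in \cite{IMP,Mo}. Theorem \ref{thm:octic} rests instead on Auroux's disconnected symplectic curves in $T^4$, described in \cite[Proposition 9]{Gi}.

The paper is organized as follows. Section \ref{sec:prelim} collects facts on positive sections, double covers and symplectic embeddings. The local models are constructed in Section \ref{sec:model}, and the extension theorem is proved in Section \ref{sec:ext}. Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:integral}. Theorem \ref{thm:octic} is proved in Appendix \ref{app}.

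\section{Preliminaries}\label{sec:prelim}

\subsection{Positive sections}
Let $(X,\omega)$ have dimension $2n$. We call a section $s$ of a complex line bundle \emph{positive} if, in a local trivialization,
\[
\omega^{n-1}\wedge d\Re s\wedge d\Im s>0\qquad\text{at every zero of } s.
\]
This is a sign condition on the Poisson bracket $\{\Re s,\Im s\}$. For any compatible almost complex structure it is equivalent to $|\del s|>|\dbar s|$ along $s^{-1}(0)$. The zero set of a positive section is a symplectic hypersurface dual to the first Chern class. Conversely, on a closed manifold every symplectic hypersurface dual to that class is the zero set of a positive section.

\begin{lemma}\label{lem:slice}
Let $(V,\omega_V)$ be symplectic and $I$ an interval. Give $S^1\times I\times V$ the form $dp\wedge du+\omega_V$, where $u\in S^1$ and $p\in I$. A complex function $w$ that does not depend on $u$ is positive if and only if each slice $w(p,\cdot)$ is positive on $V$.
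\end{lemma}

\begin{proof}
The variables $(p,u)$ do not contribute to $\{\Re w,\Im w\}$.
\end{proof}

Recall that a \emph{Liouville domain} is a compact manifold $Q$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and $\lambda$ is a positive contact form on $\del Q$. Equivalently, the field $Z$ defined by $\iota_Zd\lambda=\lambda$ points outwards along $\del Q$.

\begin{definition}
A function $w\colon Q\to\C$ on a Liouville domain is \emph{admissible} if it is positive, $U=w^{-1}(0)$ is transverse to $\del Q$, and $(U,\lambda|_U)$ is a Liouville domain.
\end{definition}

\subsection{Double branched covers}
Let $(P,\omega_P)$ be a compact symplectic manifold of dimension $2l$, and let $\pi\colon\cN\to P$ be a Hermitian line bundle with a unitary connection. Let $\nu$ be the $1$-form on $\cN$ which vanishes on horizontal vectors and equals $\frac12r^2d\theta$ on the fibers. Near the zero section, $\pi^*\omega_P+d\nu$ is the standard model for the neighborhood of a symplectic hypersurface. We write $z$ for the tautological section of $\pi^*\cN$.

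\begin{lemma}\label{lem:cover}
Let $g$ be a positive section of $\cN^{\otimes2}$. The following hold for all small $\eps>0$, and the bound on $\eps$ is uniform for compact families of sections $g$.
\begin{enumerate}
\item The section $z^2-\eps g$ is positive.
\item Suppose that $l\ge2$, that $(P,\lambda)$ is a Liouville domain, that $\cN$ is trivial and that $g$ is admissible. Then $\{z^2=\eps g\}$ is a Liouville domain for $\pi^*\lambda+\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescaling $z$ identifies the zero set with $U=\{z^2=g\}$, carrying the form $\pi^*\omega_P+\eps\,d\nu$. Orient $U$ as a branched cover of $P$; this is also its orientation as a zero set. The top power of the form is
\[
\pi^*\omega_P^{\,l}+\eps\, l\,\pi^*\omega_P^{\,l-1}\wedge d\nu+O(\eps^2).
\]
The first term is nonnegative and vanishes only where $z=0$. There $TU=TW\oplus\cN$ with $W=g^{-1}(0)$, so the second term is positive. Compactness gives (1).

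For (2), put $\alpha=\pi^*\lambda$ on $\del U$, and expand $(\alpha+\eps\nu)\wedge d(\alpha+\eps\nu)^{l-1}$ in the same way. The constant term is nonnegative and vanishes only where $z=0$. There the coefficient of $\eps$ is $(l-1)\,\alpha\wedge d\alpha^{l-2}\wedge d\nu$, which is positive because $\lambda$ is a positive contact form on $\del W$.
\end{proof}

\subsection{Symplectic embeddings of open manifolds}
We use the following case of Gromov's $h$-principle for isosymplectic embeddings. For open manifolds it holds already in codimension $2$.

\begin{theorem}[{\cite[Section 3.4.2]{Gr}, \cite[Theorem 12.1.1]{EM}}]\label{thm:h}
Let $(V,\omega_V)$ be a connected open exact symplectic manifold of dimension at most $2n-2$. Suppose there is an embedding $V\to\C^n$ whose differential is homotopic, through injective bundle maps, to a bundle map that pulls back the standard form to $\omega_V$. Then $(V,\omega_V)$ embeds symplectically in $\C^n$.
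\end{theorem}

\section{Local models}\label{sec:model}

Fix $n\ge3$ and put $d=n-2$. This section proves the following.

\begin{proposition}\label{prop:model}
There are a $2n$-dimensional Liouville domain $Q$ and admissible functions $w_m\colon Q\to\C$ $(m\ge1)$ such that:
\begin{enumerate}
\item $Q$ embeds symplectically in $\C^n$ and is homotopy equivalent to a closed $n$-manifold;
\item the functions $w_m$ all agree on a fixed neighborhood of $\del Q$;
\item $U_m=w_m^{-1}(0)$ is connected, has nonempty boundary, and $H^n(U_m)\cong\Z\oplus\Z/m$.
\end{enumerate}
\end{proposition}

\subsection{The base of the models}
Let $e^{\pm T}$ be the eigenvalues of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Choose a lattice $\Gamma\subset\R^2$ on which $\operatorname{diag}(e^{-T},e^T)$ acts by this matrix, and set
\[
M=(\R\times\R^2/\Gamma)\big/\big((u,t_1,t_2)\sim(u+T,e^{-T}t_1,e^Tt_2)\big).
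\]
This is a torus bundle over the circle with $H^2(M)\cong H_1(M)\cong\Z$. On $M\times\R$, with last coordinate $\xi_1$, consider
\[
\lambda_1=e^u\,dt_1+\xi_1e^{-u}\,dt_2 .
\]
The form $d\lambda_1$ is symplectic, and its Liouville field is $\del_u+2\xi_1\del_{\xi_1}$.

For $2\le j\le d$ take the cylinder $\R\times\R/20\Z$, with coordinates $(\xi_j,y_j)$, and the form $\lambda_j=\xi_j\,dy_j+d(\xi_jv(y_j))$. Here $v$ is a periodic function with $v(y)=y$ for $|y|\le2$ and $v'>-1$ everywhere. The Liouville field is $(1+v')\xi_j\del_{\xi_j}-v\,\del_{y_j}$.

The product of these manifolds is $\Sigma\times\R^d$, where $\Sigma=M\times T^{n-3}$ has dimension $n$. We give it the form $\lambda=\sum_j\lambda_j$. Its Liouville field increases $|\xi|$ wherever $\xi\neq0$, so
\[
P=\{|\xi|\le1\}=\Sigma\times D^d
\]
is a Liouville domain of dimension $2n-2$. We identify $\Sigma$ with $\{\xi=0\}$.

\begin{lemma}\label{lem:embed}
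For some $\rho>0$, the product $P\times\{|z|\le\rho\}$ embeds symplectically in $\C^n$.
\end{lemma}

\begin{proof}
Compact parts of the cylinders embed in $\C$, so it suffices to treat $n=3$. Put $V=M\times\R$. The fields $e^{-u}\del_{t_1}$ and $e^u\del_{t_2}$ frame a Lagrangian subbundle of $TV$, so $c_1(V)=0$.

Embed $M$ in $\R^6$. Its normal bundle is a stably trivial bundle of rank $3$ over a $3$-manifold, hence trivial. This gives an orientation-preserving open embedding $V\times\C\to\C^3$. The product form and the pulled-back standard form on $V\times\C$ both have $c_1=0$. Since $SO(6)/U(3)\cong\CP^3$, the only obstruction to joining them through nondegenerate $2$-forms lies in $H^2(M)\cong\Z$. Twice this obstruction is the difference of the first Chern classes, so it vanishes.

Therefore Theorem \ref{thm:h} applies to $V$. The normal bundle of the resulting symplectic embedding has $c_1=0$ and is trivial. The symplectic neighborhood theorem finishes the proof.
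\end{proof}

Near the circle $\{t_1=t_2=0\}$ of $M$, put $y_1=e^{-u}t_2$ and $p=\xi_1y_1-e^ut_1$. After scaling $\Gamma$ by a large factor, the functions $u$, $p$ and $x=\xi+iy\in\C^d$ are coordinates on a region
\[
B=S^1\times[-2,2]\times\Delta\subset P,\qquad \Delta=\{x\in\C^d: |\xi|\le1,\ |y|\le2\},
\]
where $S^1=\R/T\Z$. In these coordinates
\begin{equation}\label{eq:lambda}
\lambda=p\,du+\xi\cdot dy+d(\xi\cdot y)-dp,\qquad d\lambda=dp\wedge du+\textstyle\sum_j d\xi_j\wedge dy_j .
\end{equation}
Let $E$ be the closure of $P\setminus B$. Each slice $B\cap\{\xi=\text{const}\}$ is a tubular neighborhood of a circle in $\Sigma$. Hence $(E,E\cap B)$ is homotopy equivalent to $(\Sigma^\circ,\del\Sigma^\circ)$, where $\Sigma^\circ$ is the exterior of that circle and $\del\Sigma^\circ\cong S^1\times S^d$.

\subsection{Twisting}
Let $\varrho\colon\C^d\to[0,1]$ be a smooth function equal to $1$ for $|x|\le\frac14$ and to $0$ for $|x|\ge\frac12$. Fix a small $c\in(0,\frac1{32})$. Let $\chi\colon\R\to[0,1]$ be smooth, with $\chi=0$ for $p\le-c$, $\chi=1$ for $p\ge c$, and $\chi'>0$ in between. Write $q(x)=x_1^2+\dots+x_d^2$. For $m\ge0$ define on $B$
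\begin{equation}\label{eq:f}
f_m=q(x)-p^2-c\bigl(1+\varrho(x)(e^{i\theta}-1)\bigr),\qquad\theta=2\pi m\chi(p).
\end{equation}
We have $f_m=f_0$ outside $\{|p|\le c,\ |x|\le\frac12\}$, and $\Re f_0\le-3$ on $E\cap B$. Extend the $f_m$ smoothly over $E$, independently of $m$, with $\Re f_m\le-1$ there. Put $W_m=f_m^{-1}(0)$.

\begin{lemma}\label{lem:adm}
If $c$ is small, there is $\kappa\in(0,\frac14)$ such that $f_m-b$ is admissible for all $m$ and all $b\in\C$ with $|b|\le2\kappa$.
\end{lemma}

\begin{proof}
For all $m$, the slices $f_m(p,\cdot)$ on $\Delta$ belong to one compact family. It is given by \eqref{eq:f}, with either $|p|\le c$ and $\theta$ arbitrary, or $|p|\le2$ and $\theta=0$. On $\{|x|\le\frac14\}$ each member is holomorphic, with nonzero critical value $-p^2-ce^{i\theta}$. On $\{|x|\ge\frac14\}$ its differential is $O(c)$-close to $dq$, which is complex linear and nonzero. So all members are positive if $c$ is small, and Lemma \ref{lem:slice} shows that $f_m$ is positive.

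The conditions at the boundary involve only
\[
W_0=\{|\xi|^2=|y|^2+p^2+c,\ \ \xi\cdot y=0\}.
\]
This is transverse to $\del P$. Put $\hat\xi=\xi/|\xi|$ and $\hat y=-|\xi|\,y$. Then $(u,p,\hat\xi,\hat y)$ identifies $W_0$ with the disk bundle $\{p^2+|\hat y|^2\le1-c\}$ in $T^*(S^1\times S^{d-1})$. By \eqref{eq:lambda},
\[
\lambda|_{W_0}=p\,du+\hat y\cdot d\hat\xi-dp .
\]
The Liouville field of this form is the fiberwise radial field plus $\del_u$, and it points outwards. Hence $f_m$ is admissible.

All the conditions we checked are open and concern compact sets of data independent of $m$. They therefore persist for small $b$.
\end{proof}

Now set
\[
g_m=\begin{cases}f_m& \text{if $n$ is odd},\\ f_m^2-\kappa^2&\text{if $n$ is even},\end{cases}
\qquad U_m=\{z^2=\eps g_m\}\subset P\times\C .
\]
The functions $g_m$ are admissible and uniformly bounded. Apply Lemma \ref{lem:cover} to $g_0$. Over $B$, apply Lemma \ref{lem:cover}(1) to the compact family of slices and then Lemma \ref{lem:slice}. We obtain one $\eps>0$ such that, for every $m$, the function $z^2-\eps g_m$ is positive and $U_m$ is a Liouville domain. We take $\eps$ so small that $\eps|g_m|<\rho^2/16$ for all $m$.

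Choose a smooth function $\psi$ with $\psi=0$ on $[0,\rho/2]$, $\psi'>0$ on $(\rho/2,\infty)$ and $\psi(\rho)=1$. Then
\[
Q=\{|\xi|^2+\psi(|z|)\le1\}\subset P\times\{|z|\le\rho\}
\]
is a Liouville domain for $\lambda+\nu$. It retracts onto $\Sigma$, and it embeds in $\C^n$ by Lemma \ref{lem:embed}. Let $\psi_1$ be a cutoff function equal to $1$ on $[0,\rho/4]$ and to $0$ on $[\rho/2,\infty)$, and put
\[
w_m=z^2-\eps\bigl(g_0+\psi_1(|z|)(g_m-g_0)\bigr).
\]
These functions are admissible, have zero sets $U_m$, and agree on a fixed neighborhood of $\del Q$. Each $U_m$ is a double cover of $P$ with nonempty branch locus, so it is connected. It remains to compute $H^n(U_m)$.

\subsection{Homology of the models}
By the universal coefficient theorem, the next lemma completes the proof of Proposition \ref{prop:model}.

\begin{lemma}\label{lem:homology}
For $m\ge1$, we have $H_n(U_m)\cong\Z$, and the torsion subgroup of $H_{n-1}(U_m)$ is $\Z/m$.
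\end{lemma}

\begin{proof}
Write $W_m=S^1\times\mathcal W$. Write the double cover of $B$ defined by $z^2=\eps f_m$ as $S^1\times\mathcal G$, and put $\zeta=iz/\sqrt\eps$. For $|p|\ge c$, the sets $\mathcal W$ and $\mathcal G$ are given by
\[
q(x)=p^2+c\qquad\text{and}\qquad q(x)+\zeta^2=p^2+c .
\]
Moving $p$ towards $\pm c$ while shrinking $(x,\zeta)$ radially retracts each set onto its part over $[-c,c]$. That part is a fiber bundle over $[-c,c]$. Its fiber over $p=c$ retracts onto the real points of the quadric, by shrinking the imaginary parts. Hence
\[
\mathcal W\simeq S^{d-1},\qquad\mathcal G\simeq S^d .
\]

\emph{Case 1: $n$ is odd.} The cover $U_m\to P$ is trivial over $E$, because $\Re f_m<0$ there. Thus $U_m$ is the union of $S^1\times\mathcal G$ and two copies of $E$, glued along two copies of $E\cap B\simeq S^1\times S^d$.

We compute the class in $H_d(\mathcal G)$ of each of the two spheres $S^d$. Since $f_m\ne0$ on $\{\xi=0,\ |p|\ge c\}$, the sphere is homotopic to a lift of the boundary of $\{\xi=0,\ |p|\le c,\ |y|\le2\}$. As $p$ crosses $[-c,c]$, the fiber of $\mathcal G$ is the Milnor fiber of $q(x)+\zeta^2$ over the value $p^2+ce^{i\theta}$, trivialized near its boundary by the cutoff $\varrho$. This value winds $m$ times around $0$. So the class of our sphere is the variation of the $m$-th power of the monodromy, applied to a lift $D$ of the disk $\{x=iy\}$.

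The disk $D$ meets the vanishing sphere $S$ transversely in one point. By the Picard--Lefschetz formula, one turn has variation $\pm[S]$ on $D$, and it acts on $[S]$ by $(-1)^{d+1}=1$. Each of the two spheres therefore has class $\pm m[S]$.

The boundary $\del\Sigma^\circ$ is null-homologous in $\Sigma^\circ$. So the Mayer--Vietoris sequence reads
\[
0\to H_n(U_m)\to\Z^2\to\Z\oplus H_{n-1}(\Sigma^\circ)^2\to H_{n-1}(U_m)\to H_{n-2}(S^1\times S^d)^2,
\]
where the map on $\Z^2$ is $(i,j)\mapsto(\pm mi\pm mj,0)$. The last group is free, and so is $H_{n-1}(\Sigma^\circ)\cong H^1(\Sigma^\circ,\del\Sigma^\circ)$. The lemma follows in this case.

\emph{Case 2: $n$ is even.} Here $d\ge2$. We first compute the intersection map
\[
\Z[\Sigma]=H_n(P)\longrightarrow H_{n-2}(W_m)\cong\Z .
\]
By \eqref{eq:f}, a zero of $f_m$ on $\Sigma$ has $|y|^2\le c$, so that $\varrho=1$ there. The zeros are thus given by $e^{i\theta}=-1$ and $|y|^2=c-p^2$. They form $m$ copies of $S^1\times S^{d-1}$. These are cut out transversely and with the same sign, because $\chi'>0$.

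Each of these spheres is one of the spheres $\sqrt{p^2+ce^{i\theta}}\cdot S^{d-1}$, $|p|\le c$, which generate $H_{d-1}(\mathcal W)$. A continuous branch of the square root changes sign from one copy to the next. The antipodal map of $S^{d-1}$ has degree $(-1)^d=1$, so the $m$ contributions add up. The intersection map is therefore multiplication by $\pm m$.

The Gysin sequence
\[
0\to H_n(P\setminus W_m)\to H_n(P)\xrightarrow{\pm m}H_{n-2}(W_m)\to H_{n-1}(P\setminus W_m)\to H_{n-1}(P)
\]
has free last term $H_{n-1}(\Sigma)\cong H^1(\Sigma)$. Hence $H_n(P\setminus W_m)=0$, and the torsion of $H_{n-1}(P\setminus W_m)$ is $\Z/m$. It is generated by the image of $H_{n-1}(W_m\times S^1)\cong\Z$, where $W_m\times S^1$ is the normal circle bundle.

By Lemma \ref{lem:adm}, $f_m$ is a trivial fibration over $\{|b|\le2\kappa\}$. Over the preimage of this disk, $U_m$ is the product of $W_m$ with the annulus $\{z^2=\eps(b^2-\kappa^2),\ |b|\le2\kappa\}$. Over the rest of $P$ the cover is trivial, since $f_m\sqrt{1-\kappa^2/f_m^2}$ is a square root of $g_m$. So $U_m$ consists of two copies of the exterior of $W_m$, glued along $W_m\times S^1$. Mayer--Vietoris gives
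\[
0\to H_n(U_m)\to\Z\to H_{n-1}(P\setminus W_m)^2\to H_{n-1}(U_m)\to H_{n-2}(W_m\times S^1).
\]
The generator of $\Z$ maps to a generator of the torsion in each of the two summands, and the last group is free. Thus $H_n(U_m)\cong\Z$, and the torsion of $H_{n-1}(U_m)$ is $(\Z/m)^2/(\Z/m)\cong\Z/m$.
\end{proof}

\section{Extending hypersurfaces with contact boundary}\label{sec:ext}

Throughout this section, $(X,\omega)$ is closed of dimension $2n\ge6$, and $L\to X$ is a Hermitian line bundle with a unitary connection of curvature $-i\omega$.

\begin{theorem}\label{thm:ext}
Let $(Q,\lambda)$ be a $2n$-dimensional Liouville domain in $X$ with $d\lambda=\omega|_Q$ and $L|_Q$ trivial. Let $\{w_m\}$ be any family of admissible functions on $Q$ which agree on a fixed neighborhood of $\del Q$. Then there is a domain $Q'$, obtained from $Q$ by removing a collar, with the following property. Put $X'=X\setminus\operatorname{Int}Q'$. For every large $k$ there are closed symplectic hypersurfaces $Y_m\subset X$, dual to $kc_1(L)$ and transverse to $\del Q'$, such that:
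\begin{enumerate}
\item $Y_m\cap Q'$ is diffeomorphic to $w_m^{-1}(0)$;
\item $Y'=Y_m\cap X'$ does not depend on $m$, and the pair $(X',Y')$ is $(n-1)$-connected.
\end{enumerate}
Suppose in addition that a symplectic form $\omega'$ equals $\omega$ near $Q$ and tames some $\omega$-compatible almost complex structure. Then the $Y_m$ can be taken to be symplectic for $\omega'$ as well.
\end{theorem}

\subsection{Quantitative transversality}
Let $J$ be compatible with $\omega$. When we work with $L^k$, all norms and distances refer to the metric $k\,\omega(\cdot,J\cdot)$. The next lemma is a variant of the transversality theorems of \cite{Do,IMP,Mo}, based on a dimension count for $1$-jets as in \cite{Au02}. We need several conditions at once, so we include a proof. It replaces Donaldson's iteration by the Lov\'asz local lemma.

\begin{lemma}\label{lem:trans}
Let $N_i\subset X$ be finitely many closed submanifolds. Let $E_i\subset TX|_{N_i}$ be complex subbundles of ranks $r_i$ with $\dim N_i\le2r_i+1$. There is a constant $C$ with the following property. For every $\gamma>0$ there is $\eta\in(0,1)$ such that, for all large $k$, some section $\sigma$ of $L^k$ satisfies
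\[
\|\sigma\|_{C^2}\le C,\qquad|\dbar\sigma|+|\nabla\dbar\sigma|\le\gamma\eta,\qquad
|\sigma|+\bigl|\del\sigma|_{E_i}\bigr|\ge\eta\ \text{ on each } N_i .
\]
\end{lemma}

\begin{proof}
Let $R\ge4$ be a parameter, and let $k$ be large in terms of $R$. The constants $C$ below depend on neither $R$ nor $k$.

We recall the local picture of \cite[Section 2]{Do}. Around each $x\in X$ there are Darboux coordinates $z$ for $k\omega$ in which, on $\{|z|\le R\}$, the structure $J$ is $O(k^{-1/2})$-close to the standard one, together with its derivatives. The estimate is uniform in $x$. In a unitary gauge the connection is $d+\frac14\sum(z_jd\bar z_j-\bar z_jdz_j)$. Let $\sigma_{x,0}$ be $e^{-|z|^2/4}$, cut off between the radii $R/2$ and $R$, and put $\sigma_{x,j}=z_j\sigma_{x,0}$ for $1\le j\le n$. These sections and their first two derivatives are bounded by $Ce^{-|z|^2/8}$, and
\[
|\dbar\sigma_{x,j}|+|\nabla\dbar\sigma_{x,j}|\le Ce^{-R^2/64}e^{-|z|^2/16}.
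\]
At any point $y$ within distance $1$ of $x$, the jets $(\sigma_{x,j}(y),\del\sigma_{x,j}(y))$, $0\le j\le n$, form a basis of the space of complex linear $1$-jets. This basis and its dual basis are uniformly bounded.

Let $\Lambda\subset X$ be a maximal $1$-separated set. Put
\[
\sigma=\sum_{x\in\Lambda}\sum_{j=0}^na_{x,j}\,\sigma_{x,j},
\]
where the $a_{x,j}$ are independent and uniformly distributed in the unit disk. For every choice of coefficients,
\[
\|\sigma\|_{C^2}\le C,\qquad|\dbar\sigma|+|\nabla\dbar\sigma|\le Ce^{-R^2/64}.
\]
In particular $F_i=|\sigma|+|\del\sigma|_{E_i}|$ is $C$-Lipschitz on $N_i$.

For $x\in\Lambda$, let $\mathcal A_x$ be the event that $F_i(y)<\eta$ for some $i$ and some $y\in N_i$ within distance $1$ of $x$. For fixed $y$, condition on all coefficients other than those at $x$. We find that $F_i(y)\le t$ has probability at most $Ct^{2r_i+2}$. The relevant part of $N_i$ has an $\eta$-net with at most $C\eta^{-2r_i-1}$ points. By the Lipschitz bound, $\mathcal A_x$ has probability at most $C\eta$.

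The event $\mathcal A_x$ depends only on the coefficients at points within distance $2R$ of $x$. It is therefore independent of the collection of all but at most $CR^{2n}$ of the other events. The Lov\'asz local lemma \cite[Chapter 5]{AS} says that finitely many events, each of probability at most $p$ and each independent of the collection of all but $D$ others, can be avoided simultaneously if $ep(D+1)\le1$. So all the $\mathcal A_x$ can be avoided with $\eta=c_0R^{-2n}$, where $c_0>0$ is independent of $R$ and $k$. Finally, choose $R$ so large that $Ce^{-R^2/64}\le\gamma c_0R^{-2n}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ext}}
All modifications take place in a collar of $\del Q$ on which the $w_m$ agree. There we write $w$ for $w_m$ and $U$ for its zero set.

\subsubsection*{Step 1: normalization near the boundary}
Write the collar as $(-\eps_0,0]\times\del Q$, with $\lambda=e^t\alpha$ and $Z=\del_t$. If the collar is thin, the slices $U\cap\{t=\text{const}\}$ form an isotopy $j_t$ of contact submanifolds of $\del Q$. Put $\alpha_t=j_t^*\alpha$ and $h_t=\alpha(\del_tj_t)$.

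Replace $w(t,\cdot)$ by $w(\varsigma(t),\cdot)$, where $0\le\varsigma'\le1$, $\varsigma(t)=t$ near the inner end of the collar, and $\varsigma$ is constant near $0$. On the new zero set, $\omega^{n-1}$ is a positive multiple of
\[
dt\wedge\bigl(\alpha_\varsigma+\varsigma'\,(\dot\alpha_\varsigma-dh_\varsigma)\bigr)\wedge d\alpha_\varsigma^{\,n-2}.
\]
This is affine in $\varsigma'$. It is positive for $\varsigma'=1$ because the old $U$ is symplectic, and for $\varsigma'=0$ because $\alpha_\varsigma$ is a positive contact form. So the new function is positive, and the diffeomorphism type of the zero set is unchanged. Passing to a thinner collar, we may assume that $w$ does not depend on $t$.

The symplectic normal bundle $TU^\omega$ is invariant under translation in $t$. It projects isomorphically onto a normal bundle of $U\cap\del Q$ in $\del Q$. Hence there is a $C^0$-small function $h$ on $\del Q$, vanishing on $U\cap\del Q$, such that $d(t+h)$ vanishes on $TU^\omega$. Put $\phi=t+h+\text{const}$, with the constant and $\delta>0$ chosen so that $\mathcal C=\{|\phi|\le2\delta\}$ lies in the interior of the collar. Let $Q'\subset Q$ be the domain bounded by $\{\phi=-2\delta\}$. Put
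\[
N=\{\phi=0\},\qquad K=U\cap N .
\]

Define $V$ by $\iota_V\omega=-d\phi$. Then $\omega(Z,V)=1$, and both $Z$ and $V$ are tangent to $U$. Their symplectic complement is $\cH=\ker d\phi\cap\ker\lambda$. Along $U$ it splits as $(\cH\cap TU)\oplus TU^\omega$. Choose a compatible $J$ on $X$ such that, on $\mathcal C$:
\begin{itemize}
\item $JZ=V$ and $J\cH=\cH$;
\item along $U$, the structure $J$ preserves the splitting of $\cH$, and $dw$ is complex linear.
\end{itemize}
The last condition can be met because $w$ is positive. If $\omega'$ is given, we obtain $J$ by changing the given tamed structure only where $\omega'=\omega$, so $\omega'$ tames $J$. By construction,
\[
\vartheta=d\phi+i\lambda
\]
is a nowhere vanishing $(1,0)$-form on $\mathcal C$ with kernel $\cH$.

\subsubsection*{Step 2: the section}
Trivialize $L|_Q$. The connection form differs from $-i\lambda$ by a closed form. A gauge transformation of $L^k|_Q$ can add any closed form with periods in $2\pi i\Z$. So $L^k|_Q$ has a unitary trivialization in which
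\[
\nabla=d-i(k\lambda+\beta_k),
\]
where the $\beta_k$ lie in a fixed bounded subset of a finite-dimensional space of closed forms. In this trivialization put $\tau=e^{-k\phi}w$ on $\mathcal C$. Then
\begin{equation}\label{eq:tau}
\nabla\tau=e^{-k\phi}dw-k\tau\vartheta-i\tau\beta_k .
\end{equation}

Fix $A\ge1$ and a small $\gamma\le1/(4A)$. Apply Lemma \ref{lem:trans} to the three pairs
\begin{equation}\label{eq:pairs}
(X,TX),\qquad(N,\cH),\qquad(K,\cH\cap TU).
\end{equation}
Their dimensions are $2n$, $2n-1$, $2n-3$ and their ranks are $n$, $n-1$, $n-2$, so the lemma applies. Let $\eta$ and $\sigma$ be as it provides. On $\mathcal C$ define
\[
s=\chi_+(\phi)\,\tau+\chi_-(\phi)\,\sigma .
\]
Here $\chi_+=1$ for $\phi\le\delta$ and $\chi_+=0$ near $2\delta$, while $\chi_-=1$ for $\phi\ge-\delta$ and $\chi_-=0$ near $-2\delta$. Extend $s$ by $\sigma$ over the rest of $X'$. Extend it over $Q'$ as $w_m$ times a positive function, and let $Y_m$ be the zero set. Then (1) holds, $s$ is positive on $Q'$, and $s|_{X'}$ does not depend on $m$.

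\subsubsection*{Step 3: the main estimate}
We claim that for large $k$, at every point $y\in X'$,
\begin{equation}\label{eq:claim}
|\del s|\le A|\dbar s|\quad\Longrightarrow\quad|s|\ge\eta/2\ \text{ and }\ |\dbar s|+|\nabla\dbar s|\le2\gamma\eta .
\end{equation}
Below, $o(1)$ refers to $k\to\infty$ with $A$, $\gamma$ and $\eta$ fixed. Outside $\{-2\delta\le\phi\le\delta\}$, the difference $s-\sigma$ is exponentially small in $C^2$. There the claim follows from the estimates for $\sigma$ and the pair $(X,TX)$.

So let $-2\delta\le\phi(y)\le\delta$, and suppose that $|\del s|\le A|\dbar s|$ at $y$. In the rescaled metric we have on $\mathcal C$
\[
|dw|+|\beta_k|\le Ck^{-1/2},\quad|\dbar w|\le Ck^{-1/2}|w|,\quad|\nabla\dbar w|+|\nabla\beta_k|\le Ck^{-1},
\]
and $|k\vartheta|$ is comparable to $k^{1/2}$. Moreover $\bigl|\del w|_{\cH}\bigr|\ge C^{-1}k^{-1/2}$ wherever $|w|\le C^{-1}$. By \eqref{eq:tau}, $|\dbar\tau|\le Ck^{-1/2}|\tau|$. Since $\chi_-\sigma$ is bounded in $C^1$, the hypothesis at $y$ gives
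\begin{equation}\label{eq:main}
\bigl|e^{-k\phi}\del w-k\tau\vartheta\bigr|\le C+Ck^{-1/2}|\tau| .
\end{equation}

Put $\mu=k^{-1/2}e^{-k\phi(y)}$. From \eqref{eq:main} we get $|\tau|\le C(1+\mu)k^{-1/2}$. If $\mu\ge1$, this implies $|w|\le C/k$. Restricting \eqref{eq:main} to $\cH=\ker\vartheta$ then gives $\mu\le C+C\mu/k$. So in all cases
\begin{equation}\label{eq:bounds}
\mu\le C,\qquad|\tau|\le Ck^{-1/2},\qquad|\nabla\tau|\le C\qquad\text{at } y .
\end{equation}
In particular $\phi(y)>-\delta$, and $s=\tau+\sigma$ near $y$. Differentiating $\dbar\tau=e^{-k\phi}\dbar w-i\tau\beta_k^{0,1}$ gives
\[
|\nabla\dbar\tau|\le C|\tau|+Ck^{-1/2}(\mu+|\nabla\tau|)=o(1).
\]
This proves the second inequality in \eqref{eq:claim}. It also gives $s=\sigma+o(1)$ and $|\del s|\le A\gamma\eta+o(1)$ at $y$. We now distinguish three cases.

\begin{enumerate}
\item[(a)] $e^{-k\phi(y)}\le k^{-1}$. By \eqref{eq:tau}, $\del\tau=o(1)$ on all of $T_yX$.
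\item[(b)] $k^{-1}\le e^{-k\phi(y)}\le k^{1/4}$. Then $|\phi(y)|\le k^{-1}\log k$, so $y$ is at distance $o(1)$ from $N$. By \eqref{eq:tau} and \eqref{eq:bounds}, $\del\tau=o(1)$ on $\cH_y$.
\item[(c)] $e^{-k\phi(y)}\ge k^{1/4}$. By \eqref{eq:bounds}, $|\phi(y)|\le Ck^{-1}\log k$ and $|w(y)|\le Ck^{-3/4}$. So $y$ is at distance $o(1)$ from $K$. By \eqref{eq:tau}, $\del\tau=o(1)$ on $\cH\cap\ker\del w$. Near $K$ this is a smooth bundle, and on $K$ it equals $\cH\cap TU$.
\end{enumerate}

Let $(N_i,E_i)$ be the first, second or third pair in \eqref{eq:pairs}, according to the case. Because $\sigma$ is bounded in $C^2$, there is a point $y'\in N_i$ at distance $o(1)$ from $y$ at which $|\del\sigma|_{E_i}|\le A\gamma\eta+o(1)$. Lemma \ref{lem:trans} gives $|\sigma(y')|\ge\frac34\eta-o(1)$. Hence $|s(y)|\ge\eta/2$, and \eqref{eq:claim} is proved.

It follows that $|\del s|>A|\dbar s|$ along $Y'$. So $s$ is positive on $X$, and $Y_m$ is a symplectic hypersurface dual to $kc_1(L)$. For large $A$, the tangent spaces of $Y'$ are as close as we wish to $J$-complex hyperplanes. They are then symplectic for $\omega'$ too.

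\subsubsection*{Step 4: the Lefschetz property}
On $X'\setminus Y'$ write $\nabla s/s=dF+i\beta$, where $F=\log|s|$ and $\beta$ is a real $1$-form. Then $d\beta=-k\omega$. The form $b=2\Re(\dbar s/s)$ equals $dF-\beta\circ J$, so
\begin{equation}\label{eq:hess}
-d(dF\circ J)=-k\omega-d(b\circ J).
\end{equation}
At a critical point of $F$, the form $\nabla s/s$ is purely imaginary, so $|\del s|=|\dbar s|$. By \eqref{eq:claim}, we then have $|d(b\circ J)|\le C\gamma$, with $C$ independent of $\gamma$ and $k$. Evaluating \eqref{eq:hess} on $(v,Jv)$ shows that, if $\gamma$ is small,
\[
\operatorname{Hess}F(v,v)+\operatorname{Hess}F(Jv,Jv)<0\qquad(v\ne0).
\]
A subspace on which the Hessian is nonnegative thus contains no complex line. So the Hessian has at least $n$ negative eigenvalues.

Near $\del X'$ we have $s=e^{-k\phi}w$ and $Zw=0$, so $Z|s|^2=-2k|s|^2$. The field $Z$ is an inward normal to $\del X'$. Hence the downward gradient flow of $|s|^2$ preserves $X'$ and is transverse to $\del X'$ away from $Y'$. A small sublevel set of $|s|^2$ retracts onto $Y'$. The remaining critical points form a compact subset of the interior of $X'$. After a $C^2$-small perturbation they are nondegenerate, of index at least $n$. Up to homotopy, $X'$ is therefore obtained from $Y'$ by attaching cells of dimension at least $n$. This proves (2). \qed

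\section{Proofs of the main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
Multiply $\omega$ by $2\pi$, and take $L$ with $c_1(L)=a$ and curvature $-i\omega$. After scaling its Liouville form by a small constant, we can embed $r$ disjoint copies of the domain of Proposition \ref{prop:model} in a Darboux ball of $X$. Let $Q$ now denote their union.

Apply Theorem \ref{thm:ext} to the family of functions $w_{m_1}\sqcup\dots\sqcup w_{m_r}$, indexed by all $r$-tuples of positive integers. This gives one $k_0$ for the whole family. Let $k\ge k_0$, write $G=\Z/m_1\oplus\dots\oplus\Z/m_r$, and let $Y$ be the corresponding hypersurface. Then $Y=U\cup Y'$ with $U\cong U_{m_1}\sqcup\dots\sqcup U_{m_r}$.

The domain $Q'$ has the homotopy type of an $n$-dimensional complex. Hence
\[
H_j(X,X')\cong H^{2n-j}(Q')=0\qquad(j<n).
\]
Also $H_j(X',Y')=0$ for $j<n$. So $H_j(Y')\to H_j(X)$ is an isomorphism for $j\le n-2$. In particular $Y'$ is connected. Every component of $U$ has nonempty boundary, so $Y$ is connected too.

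This isomorphism factors through $H_j(Y)$. Therefore $H_j(Y')\to H_j(Y)$ is split injective for $j\le n-2$. The exact sequence of the pair $(Y,Y')$ gives
\[
H_{n-2}(Y)\cong H_{n-2}(X)\oplus H_{n-2}(Y,Y').
\]
By excision, duality and Proposition \ref{prop:model},
\[
H_{n-2}(Y,Y')\cong H_{n-2}(U,\del U)\cong H^n(U)\cong\Z^r\oplus G. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $X$ is connected. Denote the given symplectic form by $\omega'$, and fix a Darboux ball. Every class in $H^2(X;\R)$ has a representative vanishing on the ball. So $\omega'$ can be approximated by a symplectic form $\omega$ which has rational class and equals $\omega'$ on the ball. If the approximation is close, $\omega'$ tames some $\omega$-compatible almost complex structure. After multiplying both forms by an integer, $[\omega]$ has an integral lift $a$.

Choose $r\in\{1,2\}$ so that $b_{n-2}(X)+r$ is odd. Run the preceding proof in this ball, using the last assertion of Theorem \ref{thm:ext}. For any fixed large $k$ we obtain connected $\omega'$-symplectic hypersurfaces $Y_m$ dual to $ka$ with
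\[
H_{n-2}(Y_m)\cong H_{n-2}(X)\oplus\Z^r\oplus\Z/m\qquad(m\ge1).
\]
The torsion subgroups have distinct orders, so no two $Y_m$ are homotopy equivalent.

Now let $n=3$. The adjunction formula $c(TY_m)=c(TX)(1+ka)^{-1}|_{Y_m}$ shows that $c_1^2(Y_m)$ and $c_2(Y_m)$ are independent of $m$, and that both equal $k^3a^3+O(k^2)$. Write $e$ for the Euler characteristic and $\operatorname{sign}$ for the signature. For large $k$, both
\[
2e+3\operatorname{sign}=c_1^2\qquad\text{and}\qquad 2e-3\operatorname{sign}=4c_2-c_1^2
\]
are positive. So a compact complex surface homotopy equivalent to $Y_m$, with either orientation, would have $c_1^2>0$. It would then be projective \cite[Section IV.6]{BHPV}, and its first Betti number would be even. But $b_1(Y_m)=b_1(X)+r$ is odd.
\end{proof}

\appendix

\section{Symplectic octics in $\CP^3$}\label{app}

We prove Theorem \ref{thm:octic} by taking double covers of a quartic surface. Normalize $\FS$ so that it represents the hyperplane class $h$.

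Let $A$ be the Jacobian of a curve of genus $2$, and let $\omega_A$ be the flat K\"ahler form representing its principal polarization. In suitable linear coordinates, $A=\R^4/\Z^4$ and $\omega_A=dt_1\wedge dt_2+dt_3\wedge dt_4$. Twice the theta divisor defines a map $\pi\colon A\to\CP^3$ with $\pi^*h=2[\omega_A]$. This map embeds $A/\pm1$ as a quartic whose singularities are $16$ nodes, the images of the $2$-torsion points \cite[Chapter 10]{BL}.

\begin{lemma}\label{lem:kummer}
Let $A^\circ$ be the complement in $A$ of $16$ small balls centered at the $2$-torsion points. There are a smooth quartic $S\subset\CP^3$ and a symplectic embedding $(A^\circ/\pm1,2\omega_A)\to(S,\FS)$. The complement of the image consists of $16$ Milnor fibers of nodes, and $h$ vanishes on them.
\end{lemma}

\begin{proof}
Near a $2$-torsion point, choose linear complex coordinates $\zeta$ in which $|\zeta|^2$ is a potential for $2\omega_A$. Since $\pi$ is even, $\pi^*\FS$ has an even local potential $\varphi=O(|\zeta|^4)$. For small $\eps>0$, a regularized maximum of $|\zeta|^2$ and $\varphi+\eps$ equals $\varphi+\eps$ near $0$ and equals $|\zeta|^2$ outside a small ball.

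Using these potentials we obtain an invariant form $\omega_1$, cohomologous to $\pi^*\FS$. It equals $2\omega_A$ on $A^\circ$, equals $\pi^*\FS$ near the $16$ points, and is K\"ahler away from them. The difference $\omega_1-\pi^*\FS$ has an invariant primitive vanishing near the $16$ points. Moser's argument for the linear path of forms then embeds $(A^\circ/\pm1,2\omega_A)$ in the smooth part of the nodal quartic. Symplectic parallel transport in a generic pencil carries this embedding to a nearby smooth quartic $S$. The vanishing cycles lie in small balls of $\CP^3$, so $h$ vanishes on the Milnor fibers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:octic}]
We start from Auroux's configuration \cite[Proposition 9]{Gi}. Consider the maps $A\to\R/\Z$ given by
\[
\ell_1=t_1,\qquad\ell_2=t_2-t_3,\qquad\ell_3=t_2+t_3,\qquad\ell_4=t_4 .
\]
A \emph{torus of type $ij$} is a fiber of $(\ell_i,\ell_j)$; it is dual to $d\ell_i\wedge d\ell_j$. We use the types $12$, $34$, $13$ and $42$. All four are symplectic, with the symplectic orientation, and their dual forms add up to $2\omega_A$. Types $12$ and $34$ meet transversely and positively, and so do types $13$ and $42$. Any other two types share one of the $\ell_i$, so generic tori of these types are disjoint.

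Take two generic tori of each type, together with their images under $-1$. They avoid the $2$-torsion points. By Lemma \ref{lem:kummer} they descend to two disjoint nodal symplectic curves in $S$: a curve $V_+$ made of types $12$ and $34$, and a curve $V_-$ made of types $13$ and $42$.

The curve $V=V_+\cup V_-$ is dual to $4h$. Indeed, both classes pull back to $8[\omega_A]$ on $A^\circ$ and vanish on the Milnor fibers. The Milnor fibers are attached along rational homology spheres, and $H^2(S)$ is torsion free, so the classes agree.

Let $\nu_\pm$ be disjoint regular neighborhoods of $V_\pm$. Add a generic nearby parallel copy of each torus, and smooth all the nodes symplectically. This gives a smooth symplectic curve $W_0\subset\nu_+\cup\nu_-$ which is homologous to $2V$ inside $\nu_+\cup\nu_-$.

Choose tori
\[
T=\{t_1=a,\ t_2-t_3=b\}\subset V_+,\qquad T'=\{t_1=a',\ t_2+t_3=b'\}\subset V_-,
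\]
with $a<a'<a+1$. Choose $(\bar t_2,\bar t_3)$ with $\bar t_2-\bar t_3=b$ and $\bar t_2+\bar t_3=b'$. The annulus
\[
\Lambda=\{a\le t_1\le a',\ t_2=\bar t_2,\ t_3=\bar t_3\}
\]
joins $T$ to $T'$. By genericity it meets no other torus and is disjoint from $-\Lambda$. We may assume that it lies in $A^\circ$, and we regard it as a subset of $S$.

A thin neighborhood of $\Lambda$ is $S^1\times I\times\Delta$. Here $S^1$ and $I$ have coordinates $t_4$ and $t_3$, and $\Delta$ is a disk around a segment in the $(t_1,t_2)$-plane. In this neighborhood, $W_0$ is the product of $S^1$ with a trivial braid on two strands. Insert $m$ half twists in the braid. The resulting curve $W_m$ is homologous to $W_0$. It is symplectic, since the form restricts to $2\,dt_3\wedge dt_4$ on the product of $S^1$ with any braid.

The normal bundle $\cN$ of $S$ has $c_1=4h$, so $W_m$ is the zero set of a positive section of $\cN^{\otimes2}$. Lemma \ref{lem:cover}(1) embeds the double cover $Y_m$ of $S$ branched along $W_m$ as a symplectic hypersurface near $S$. It is connected and has class $2[S]$, that is, degree $8$.

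It remains to compute $H_1(Y_m)$. The double cover of $\Delta$ is an annulus. Its core $\gamma$ covers the segment, and a half twist lifts to the Dehn twist along $\gamma$. So, as in \cite{ADK}, $Y_m$ is obtained from $Y_0$ by a surgery on the torus $\mathcal T=S^1\times\gamma$ which covers $\Lambda$. The surgery kills $\mu\pm m\gamma$, where $\mu$ is the meridian of $\mathcal T$ and $\gamma$ is pushed off $\mathcal T$.

The cover $Y_0\to S$ is trivial over $\del\nu_+$. Indeed, a loop in $\del\nu_+$ bounds a surface $D$ in the simply connected manifold $S$, and $D\cdot W_0=2D\cdot V$ is even. Let $M_1\subset Y_0$ be one of the two lifts of $\del\nu_+$. We may assume that $\del\nu_+$ crosses $\Lambda$ transversely in a single circle. Then $\gamma\cdot M_1=\pm1$, and hence
\[
H_1(Y_0)=G_0\oplus\Z\gamma
\]
for some finitely generated group $G_0$.

Finally, take a generic loop $\{t_4=\text{const}\}$ in $T$. The normal circles over it form a torus in $\del\nu_+$ which meets $\Lambda$ transversely once. The lift of this torus to $M_1$ meets $\mathcal T$ transversely once. Thus $\mu=0$ in $H_1(Y_0\setminus\mathcal T)$, and this group equals $H_1(Y_0)$. We conclude that
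\[
H_1(Y_m)\cong H_1(Y_0)/\langle m\gamma\rangle\cong G_0\oplus\Z/m. \qedhere
\]
\end{proof}

\end{document}
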